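\documentclass[a4paper,leqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{tikz-cd}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rHt}{\widetilde{\mathrm{H}}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Db}{\operatorname{D}^b}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
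\newcommand{\OG}{\mathrm{OG}10}
\newcommand{\Kn}{\mathrm{K}3^{[n]}}
\newcommand{\ctr}{\mathbin{\lrcorner}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\setlist[enumerate]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\title[Hodge isometries across deformation types]{Hodge isometries across deformation types via Lagrangian correspondences and hyperholomorphic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adapting a strategy of Markman, we apply twisted hyperholomorphic Fourier--Mukai kernels to Lagrangian correspondences and obtain semiregular complexes on products of hyperk\"ahler varieties of different deformation types. We deduce that every rational Hodge isometry between the transcendental lattices of a variety of $\OG$-type and a variety of $\Kn$-type is algebraic, for all $n$ and all Picard numbers. More generally, this holds for any two of the known deformation types other than $\mathrm{OG}6$.
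\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Much of the geometry of a projective hyperk\"ahler manifold $X$ is encoded in its rational transcendental lattice $T(X)\subset\rH^2(X,\Q)$, equipped with the Beauville--Bogomolov--Fujiki (BBF) form. Since the period map is surjective, one and the same lattice occurs for manifolds of many dimensions and deformation types, which need not have any visible relation to each other. The Hodge conjecture predicts that they are nevertheless related by algebraic cycles. For K3 surfaces, this prediction goes back to a question of Shafarevich.

\begin{conjecture}\label{conj:main}
Let $X$ and $Y$ be projective hyperk\"ahler manifolds. Every Hodge isometry $T(X)\to T(Y)$ is induced by an algebraic cycle on $X\times Y$ with rational coefficients.
\end{conjecture}

Buskin \cite{buskin} proved this for K3 surfaces, and Huybrechts \cite{huybrechts} gave a second proof. Markman \cite{markmanalgebraic} treated two varieties of $\Kn$-type with the same $n$, by deforming a hyperholomorphic vector bundle along twistor lines. For generalized Kummer varieties, and for certain other varieties with transcendental lattice of small rank, one can use the Kuga--Satake construction instead \cite{voisinkummer,varesco,floccari,floccarifu}; see also \cite{kamenovakumar} for varieties of large Picard number.

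Hartlieb--Shah \cite{hs} recently constructed hyperholomorphic bundles on products of two manifolds of $\OG$-type, and used them to prove the Lefschetz standard conjecture and the D-equivalence conjecture in that deformation type. Like Markman's, their bundles relate two manifolds of the same type. The known correspondences between $\OG$-type and $\Kn$-type come from special models, namely resolutions of singular moduli spaces and intermediate Jacobian fibrations of cubic fourfolds, see for instance \cite{ffz}.

In this paper we compare different deformation types without assuming that such a model exists. Twistor lines cannot be used for this directly. If $Y$ is of $\Kn$-type with Picard number one, then the lattice shared by $X$ and $Y$ has signature $(2,20)$, and its period domain contains no twistor line.

Our starting point is an idea from Markman's work on Weil classes \cite{markmansecant}: a derived equivalence can turn the noncommutative deformations along which an object extends into ordinary ones. Here is how we use it. We first find hyperk\"ahler manifolds $V_1$ and $V_2$ of the two given types which contain smooth coisotropic submanifolds fibered over the same K3 surface,
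\[
\begin{tikzcd}
V_1 & Z_1 \arrow[l,hook'] \arrow[rd,"p_1"'] & & Z_2 \arrow[r,hook] \arrow[ld,"p_2"] & V_2.\\
 & & S & &
\end{tikzcd}
\]
The fiber product $L=Z_1\times_S Z_2$ is Lagrangian in $V_1\times V_2$. As a submanifold it only follows the deformations of $S$. However, the sheaf $\cO_L$ is semiregular, and its Mukai vector is invariant under the orthogonal Lie algebra of the full Mukai lattice of $S$, which has signature $(4,20)$.

Next, we apply a hyperholomorphic equivalence to each factor. We choose the two equivalences so that a prescribed subspace of signature $(2,20)$ of the Mukai lattice is moved into the second cohomology of both Fourier--Mukai partners. By Perry's semiregularity theorem \cite{perry}, the image of $\cO_L$ then deforms over a $20$-dimensional family of pairs of projective varieties. This leads to our main result.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:mainintro}
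Conjecture \ref{conj:main} holds if one of $X$ and $Y$ is of $\OG$-type and the other is of $\Kn$-type, for any $n\geq1$. More generally, it holds whenever each of $X$ and $Y$ is a K3 surface or is of $\Kn$-, generalized Kummer or $\OG$-type. The two types and the two dimensions are allowed to differ.
\end{theorem}

The generalized Kummer varieties are included by reduction to K3 surfaces, using the results quoted above. Example \ref{ex:new} gives a family of pairs for which the special models are not available, even after a rational Hodge isometry. As applications, we obtain the following.

\begin{corollary}[Corollaries \ref{cor:cm} and \ref{cor:partners}]
Let $X$ be a projective hyperk\"ahler manifold of $\OG$-type.
\begin{enumerate}
\item Suppose that $Y$ is of one of the types in Theorem \ref{thm:mainintro}, that $T(Y)$ is Hodge isometric to $T(X)$, and that its field of Hodge endomorphisms is $\Q$ or a CM field. Then all Hodge classes in $\rH^2(X,\Q)\otimes\rH^2(Y,\Q)$ are algebraic.
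\item If $X$ has Picard number at least $3$, then $T(X)$ is identified with the transcendental lattice of a variety of $\Kn$-type, for some $n$, by algebraic correspondences in both directions. If the Picard number is at least $5$, one can take a K3 surface.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:mainintro} stops short of the Hodge conjecture for $X\times Y$. It does not cover real multiplication, or Hodge isomorphisms which multiply the BBF form by a non-square. These cases remain open in general for K3 surfaces as well, the proof announced in \cite{openai} having been withdrawn. We also leave one of the known deformation types untreated.

\begin{question}
Does Conjecture \ref{conj:main} hold when $X$ or $Y$ is of $\mathrm{OG}6$-type?
\end{question}

\subsection{Outline of the paper}
Section \ref{sec:background} collects the results we use on the LLV algebra, hyperholomorphic kernels and semiregularity. In Section \ref{sec:lagrangian} we study the symmetries and the obstruction theory of a Lagrangian correspondence. The coisotropic submanifolds $Z_1$ and $Z_2$ are constructed in Section \ref{sec:cores}. In Section \ref{sec:construction} we choose the equivalences and deform the resulting complex. The results above are deduced in Section \ref{sec:applications}.

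\section{Background}\label{sec:background}

Cohomology and N\'eron--Severi groups have rational coefficients unless stated otherwise. We write $(\alpha,\beta)$ for the BBF form. A linear map between subspaces of the cohomology of two projective manifolds is \emph{algebraic} if it is the restriction of the action of an algebraic cycle. Until Section \ref{sec:applications}, ``$\Kn$-type'' includes the condition $n\geq2$.

\subsection{The LLV algebra}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$. Its extended Mukai lattice is
\[\rHt(X)=\Q e\oplus\rH^2(X)\oplus\Q f,\]
where $e$ and $f$ are isotropic, orthogonal to $\rH^2(X)$, and satisfy $(e,f)=-1$. By Looijenga--Lunts and Verbitsky \cite{ll,verbitsky}, the Lefschetz $\mathfrak{sl}_2$-triples generate an action of $\so(\rHt(X))$ on $\rH^*(X)$. We use the following properties, for which we also refer to \cite{taelman} and \cite[Section 2.1]{hs}.

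Cup product with $\lambda\in\rH^2(X)$ corresponds to the operator
\[e_\lambda\colon\quad e\mapsto\lambda,\qquad \alpha\mapsto(\lambda,\alpha)f,\qquad f\mapsto0.\]
We write $\exp(\lambda)$ for its exponential, on $\rHt(X)$ as well as on $\rH^*(X)$. The grading operator acts on $\rH^k(X)$ by $k-2n$, and on $e$, $\rH^2(X)$, $f$ by $-2$, $0$, $2$. The subalgebra $\so(\rH^2(X))$ acts by derivations and annihilates the Chern classes. If $\sigma$ is the symplectic form, then the element of $\so(\langle\sigma,\bar\sigma\rangle)$ sending $\sigma$ to $2\sigma$ acts on $\rH^{p,q}(X)$ by $p-q$.

The subring $\SH(X)$ generated by $\rH^2(X)$ is an irreducible subrepresentation of multiplicity one. The Poincar\'e pairing is nondegenerate on it, and its orthogonal complement is the unique complementary subrepresentation. An LLV-equivariant isometry $\Psi\colon\rH^*(X)\to\rH^*(X')$, in the sense of \cite[Definition 2.1]{hs}, respects this decomposition. For the known deformation types it comes with an isometry $\widetilde\Psi\colon\rHt(X)\to\rHt(X')$, and $\Psi$ and $\widetilde\Psi$ induce the same isomorphism of Lie algebras.

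\begin{lemma}\label{lem:lsc}
Let $X$ be projective of $\Kn$- or $\OG$-type, of dimension $2n$, and let $h$ be ample. Then the K\"unneth projectors, the inverse of $h^{2n-2}\colon\rH^2(X)\to\rH^{4n-2}(X)$, and the class $q^\vee\in\rH^4(X)$ dual to the BBF form are algebraic.
\end{lemma}
\begin{proof}
The first two assertions follow from the Lefschetz standard conjecture, proved in \cite{cm} and \cite[Theorem 6.1]{hs}. By the Fujiki relation,
\begin{equation}\label{eq:fujiki}
\int_Xh^{2n-2}\alpha\beta=c\,(\alpha,\beta)+c'(h,\alpha)(h,\beta),\qquad c\neq0.
\end{equation}
Hence the inverse Lefschetz map is given by $c^{-1}$ times the dual BBF tensor in $\rH^2(X)\otimes\rH^2(X)$, plus a multiple of $h\otimes h$. Now restrict to the diagonal.
\end{proof}

\subsection{Hyperholomorphic kernels with prescribed slope}
Fix $\Kn$- or $\OG$-type, and let $\Lambda$ be its BBF lattice. This lattice is even, contains three orthogonal copies of the hyperbolic plane $U$, and has cyclic discriminant group. By Eichler's criterion \cite[Proposition 3.3]{ghs} and the known monodromy groups \cite{markmansurvey,onorati}, vectors of divisibility one with a given square form a single monodromy orbit.

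By Amerik--Verbitsky, the K\"ahler cone is a chamber for the locally finite arrangement of walls in the positive cone which are orthogonal to MBM classes. Moreover, there is a constant $m_0$ such that $-m_0<(z,z)<0$ for every primitive MBM class $z$, see \cite[Theorems 2.21 and 2.22]{hs}. We fix a multiple $k_0>m_0$ of $4$. When two deformation types are in play, we take the same constants for both.

\begin{definition}
A vector $B\in\Lambda_\Q$ is \emph{admissible} if $B-\gamma/k\in\Lambda$ for a positive multiple $k$ of $k_0$ and an isotropic vector $\gamma\in\Lambda$ of divisibility one.
\end{definition}

\begin{lemma}\label{lem:admissible}
Let $k$ be a positive multiple of $k_0$. Suppose that $\beta\in\Lambda$ satisfies $2k\mid(\beta,\beta)$ and $(\beta,\Lambda)+k\Z=\Z$. Then $\beta$ is congruent modulo $k\Lambda$ to an isotropic vector of divisibility one. In particular, $\beta/k$ is admissible.
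\end{lemma}
\begin{proof}
The hypotheses only depend on $\beta$ modulo $k\Lambda$. Write $\Lambda=U\oplus\Lambda'$ and $\beta=(a,b,y)$, with $(y,\Lambda')=d\Z$. Then $\gcd(a,b,d,k)=1$. Changing $a$ and then $b$ by multiples of $k$, we may assume that $a\neq0$ and that $b$ is prime to $\gcd(a,d)$. Now $\beta$ has divisibility one. By Eichler's criterion, $\beta=u_1+\frac12(\beta,\beta)u_2$ for a standard basis $u_1,u_2$ of some hyperbolic plane, so $\beta\equiv u_1$ modulo $k\Lambda$.
\end{proof}

For $\phi\in\Orth(\Lambda_\Q)$, let $\fM_\phi$ be the moduli space of pairs of marked manifolds $(X,\eta,X',\eta')$ such that $\eta'^{-1}\phi\eta$ is a Hodge isometry taking some K\"ahler class to a K\"ahler class. A connected component $\fM^0_\phi$ lies over two components $\fM_1,\fM_2$ of the moduli space of marked manifolds. It surjects onto $\fM_1$ and contains every point of $\fM_\phi$ lying over $\fM_1\times\fM_2$, by \cite[Lemma 5.14]{markmanalgebraic} and \cite[Lemma 1.2]{msyz}.

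For a twisted vector bundle $\cQ$ we denote by $\kappa(\cQ)$ its Chern character normalized to have no term of degree two. On a projective manifold this class is algebraic.

\begin{theorem}[Markman, Kapustka--Kapustka, Hartlieb--Shah]\label{thm:kernels}
Let $k$ be a positive multiple of $k_0$. There exist $\phi_k\in\Orth(\Lambda_\Q)$, a component $\fM^0_{\phi_k}$, and an isotropic vector $\gamma\in\Lambda$ of divisibility one with the following property. For each $(X,\eta,X',\eta')\in\fM^0_{\phi_k}$ with $X$ projective, there is a twisted vector bundle $\cQ$ on $X\times X'$, of rank $r$ divisible by $k$, such that:
\begin{enumerate}
\item $\cQ$ is the kernel of an equivalence of twisted derived categories.
\item The map $\Psi$ given by $\kappa(\cQ)\sqrt{\td(X\times X')}$ is LLV-equivariant. The isometry $\widetilde\Psi$ exchanges the lines $\Q e$ and $\Q f$, and equals $\pm\eta'^{-1}\phi_k\eta$ on $\rH^2(X)$.
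\item The characteristic class of $\bbP(\cQ)$ in $\rH^2(X\times X',\Z/r)$ is the reduction of an integral class whose component on $X$ is $\frac rk\eta^{-1}(\gamma)$.
\end{enumerate}
In $\OG$-type, $\phi_k$ is the composition of the reflection in a vector of divisibility one and square $2k$ with an element of $\Orth(\Lambda)$.
\end{theorem}
\begin{proof}
For $\OG$-type, the bundle is that of \cite[Theorem 5.8]{hs}, deformed by \cite[Theorems 2.17 and 2.18]{hs}. The cohomological statements are \cite[Lemmas 2.16, 5.6 and 6.2, and Corollary 6.5]{hs}.

For $\Kn$-type, take Markman's bundle \cite{markmanalgebraic} attached to the Mukai vector $(k,H,s)$ on a K3 surface with Picard group $\Z H$, where $(H,H)=2ks$ and $\gcd(k,s)=1$. Its deformations give equivalences by \cite[Theorem 2.3]{kapustka}; see \cite[Section 1]{msyz} for a summary. On the Hilbert scheme its slope $c_1/r$ is $H/k-\delta/2$, where $2\delta$ is the class of the Hilbert--Chow divisor. Since $4\mid k$, Lemma \ref{lem:admissible} applies to $H-\frac k2\delta$, which gives (iii).
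\end{proof}

We regard a $\theta$-twisted complex, for $\theta\in\rH^2(X,\mu_r)$, as a complex of weight one on the corresponding $\mu_r$-gerbe. The gerbe has the same rational cohomology as $X$. This defines the Chern character and the Mukai vector $v=\ch\cdot\sqrt{\td}$ of such a complex, and both are algebraic.

\begin{corollary}\label{cor:kernels}
Let $X$ be projective of $\Kn$- or $\OG$-type, and let $B\in\NS(X)$ be admissible. Let $z\in\NS(X)$ be a nonzero class orthogonal to an ample class, such that $(z,z)$ has odd valuation at some prime $\ell>m_0$. Then there exist a projective manifold $X'$ of the same type, a class $\theta\in\rH^2(X',\mu_r)$ which lifts to integral cohomology, and an equivalence
\[\Phi\colon\Db(X)\to\Db(X',\theta)\]
whose kernel acts on cohomology by $\Psi\circ\exp(-B)$. Here $\Psi$ is as in Theorem \ref{thm:kernels}, and $\widetilde\Psi(z)$ is orthogonal to an ample class on $X'$.
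\end{corollary}
\begin{proof}
Let $k$ be as in the definition of admissibility. Choose a marking with $(X,\eta)\in\fM_1$ and $\eta^{-1}(\gamma)/k\equiv-B$ modulo integral classes. Every nonzero integral multiple of $\phi_k\eta(z)$ has square divisible by $\ell$, so it is not an MBM class. Hence, for a general ample class $h\in z^\perp$, the vector $\phi_k\eta(h)$ lies on no wall for the period $\phi_k\eta(\rH^{2,0}(X))$. By \cite[Theorem 5.16]{markmansurvey} it is a K\"ahler class for some $(X',\eta')\in\fM_2$ with that period. Then $(X,\eta,X',\eta')\in\fM^0_{\phi_k}$, and $\widetilde\Psi(z)$ is orthogonal to this ample class.

Consider $\cQ$ on the gerbe of $\mathrm{SL}_r$-liftings of $\bbP(\cQ)$, where its Chern character is $\kappa(\cQ)$. This gerbe is the external tensor product of a gerbe on $X$ and a gerbe $\theta$ on $X'$. By (iii), the first is the gerbe of $r$-th roots of a line bundle with first Chern class $rB$. Tensoring with the inverse of the universal root removes the twist along $X$ and multiplies the Chern character by $\exp(-B)$.
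\end{proof}

\subsection{Semiregularity}
An object $E$ of $\Db(W,\theta)$ is \emph{semiregular} if the trace map $\Ext^2(E,E)\to\HH_{-2}(\Db(W,\theta))$ is injective. This property is preserved by Fourier--Mukai equivalences \cite[Section 2]{perry}. We need the twisted form of Perry's theorem, which builds on work of Buchweitz--Flenner and Pridham \cite{bf,pridham}.

\begin{theorem}[{\cite[Theorems 1.1, 3.2 and 4.1]{perry}}]\label{thm:perry}
Let $\mathcal W\to\mathcal B$ be a smooth projective family over a complex variety, let $0\in\mathcal B$, and let $\theta\in\rH^2(W_0,\mu_r)$ be a class which lifts to integral cohomology. Let $E\in\Db(W_0,\theta)$ be semiregular with $\Ext^{<0}(E,E)=0$, and let $D\in\NS(W_0)$. If $\exp(D)\ch(E)$ extends to a flat section over $\mathcal B$, then this section is algebraic on all fibers near $0$.
\end{theorem}

To match this with the cited statements, one absorbs $D$ into $\theta$ by taking a root of a line bundle, and extends $\theta$ over an \'etale neighborhood of $0$. The class of $E$ then extends to a section of the relative topological K-theory by \cite[Theorem 3.2]{perry}, a result due to Hotchkiss. By \cite[Theorem 4.1]{perry}, the stack of twisted complexes is smooth over the base at $E$.

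\section{Lagrangian correspondences}\label{sec:lagrangian}

In this section $V_1$ and $V_2$ are hyperk\"ahler manifolds of dimensions $2n_1$ and $2n_2$, with K3 surfaces allowed. We fix a connected submanifold $L\subset W=V_1\times V_2$ which is Lagrangian for a symplectic form $\sigma=\sigma_1+\sigma_2$. Its normal bundle is $\Omega_L$, so Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq:grr}
v(\cO_L)=(L\hookrightarrow W)_*\sqrt{\td(T_L)/\td(\Omega_L)}=(L\hookrightarrow W)_*\exp\bigl(\tfrac12c_1(L)\bigr).
\end{equation}

\begin{lemma}\label{lem:invariance}
Let $S$ be a K3 surface. For $a=1,2$, let $\mu_a\colon\rH^2(S)\to\rH^2(V_a)$ be an isometric embedding and let $\nu_a\in\Q^*$. Assume that
\[\bigl(\mu_1(\alpha)/\nu_1+\mu_2(\alpha)/\nu_2\bigr)|_L=0\qquad\text{for all }\alpha\in\rH^2(S).\]
Extend $\mu_a$ to an isometric embedding $j_a\colon\rHt(S)\to\rHt(V_a)$ by $j_a(e)=\nu_ae$ and $j_a(f)=f/\nu_a$. Then $[L]$ is annihilated by $\so(\rHt(S))$, acting on $\rH^*(V_1)\otimes\rH^*(V_2)$ through $j_1$ and $j_2$.
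\end{lemma}
\begin{proof}
The embedding $\so(\rHt(S))\to\so(\rHt(V_a))$ defined by $j_a$ sends $e_\alpha$ to $e_{\mu_a(\alpha)/\nu_a}$, and preserves the grading operator. Thus $[L]$ is annihilated by each $e_\alpha$. It has weight zero, as it lies in the middle degree. It is therefore annihilated by every Lefschetz $\mathfrak{sl}_2$-triple of $S$, and these generate $\so(\rHt(S))$.
\end{proof}

The next proof compares an upper bound for $\Ext^2$ with the rank of the action of Hochschild cohomology. We take this method from \cite{markmansecant}; see \cite{beckmann} for the obstruction theory of Lagrangian submanifolds of a single hyperk\"ahler manifold.

\begin{proposition}\label{prop:semiregular}
Suppose that $W$ is projective, that $\rH^2(W)\to\rH^2(L)$ is surjective, and that $\sigma_1|_L\neq0$. Then $\cO_L$ is semiregular. The submanifold $L$ is also semiregular in the sense of Bloch.
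\end{proposition}
\begin{proof}
The hypotheses give $h^{2,0}(L)=1$. Since $\mathcal{E}xt^p(\cO_L,\cO_L)\simeq\Omega^p_L$, the local-to-global spectral sequence shows that
\[\dim\Ext^2(\cO_L,\cO_L)\leq h^{1,1}(L)+2.\]
The composition $\HH^2(W)\to\Ext^2(\cO_L,\cO_L)\to\HH_{-2}(W)$ is the action on the Hochschild class of $\cO_L$. By \cite[Theorem 1.4]{crv}, it is identified with the contraction $\xi\mapsto\xi\ctr v(\cO_L)$ on
\[\rH^0(\textstyle\bigwedge^2T_W)\oplus\rH^1(T_W)\oplus\rH^2(\cO_W).\]
It suffices to show that this map has rank at least $h^{1,1}(L)+2$. The three summands change the cohomological degree by $-2$, $0$ and $2$, and the term of lowest degree in $v(\cO_L)$ is $[L]$. So the rank is at least the sum of the ranks of $\xi\mapsto\xi\ctr[L]$ on the three summands.

We first note that, for $\alpha\in\rH^2(W,\bbC)$, the equation $\alpha\cdot[L]=0$ forces $\alpha|_L=0$. Indeed, if $\omega$ is a K\"ahler class on $W$, surjectivity gives $\int_L\alpha\beta\omega^{\dim L-2}=0$ for all $\beta\in\rH^2(L)$, and hard Lefschetz applies. In particular, $\sigma_1\cdot[L]$ and $\bar\sigma_1\cdot[L]$ are nonzero. Thus $\rH^2(\cO_W)$ contributes at least $1$.

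Contraction with $\xi\in\rH^1(T_W)$ is a derivation. Applying it to $\sigma\cdot[L]=0$, we find
\[\sigma\cdot(\xi\ctr[L])=-(\xi\ctr\sigma)\cdot[L].\]
As $\xi\ctr\sigma$ runs through $\rH^{1,1}(W)$, the summand $\rH^1(T_W)$ contributes at least $h^{1,1}(L)$. On this summand the contraction factors through Bloch's semiregularity map on $\rH^1(N_{L/W})\simeq\rH^1(\Omega_L)$, which is therefore injective.

Finally, cup product with $\sigma_a$ and contraction with $\sigma_a^{-1}$ generate a copy of $\mathfrak{sl}_2$, for which $\rH^{p,q}(V_a)$ has weight $p-n_a$. Suppose that both contractions annihilate $[L]$. Then $[L]$ is a sum of lowest weight vectors for $\mathfrak{sl}_2\times\mathfrak{sl}_2$. The two weights of each of them are nonpositive and add up to zero, so they vanish. Hence $\sigma_1\cdot[L]=0$, a contradiction. So $\rH^0(\bigwedge^2T_W)$ contributes at least $1$.
\end{proof}

\section{Coisotropic submanifolds fibered over K3 surfaces}\label{sec:cores}

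\begin{definition}\label{def:core}
Let $V$ be a hyperk\"ahler manifold of dimension $2n$. A \emph{K3 core} of $V$ is a submanifold $i\colon Z\hookrightarrow V$ of dimension $n+1$ with a smooth morphism $p\colon Z\to S$ to a K3 surface, such that:
\begin{enumerate}
\item the fibers of $p$ are connected and simply connected;
\item $i^*\colon\rH^2(V)\to\rH^2(Z)$ is an isomorphism;
\item there are an isometric embedding $\mu\colon\rH^2(S)\to\rH^2(V)$ and $\lambda\in\Q^*$ with $i^*\mu=\lambda p^*$.
\end{enumerate}
We denote by $C\subset\rH^2(V)$ the orthogonal complement of the image of $\mu$.
\end{definition}

The map $\mu$ is then a morphism of Hodge structures, $C$ is a negative definite space of Hodge classes, and $Z$ is Lagrangian in $S\times V$ for a suitable symplectic form.

\begin{example}\label{ex:k3n}
Let $S$ be a K3 surface with $\Pic(S)=\Z H$ and $(H,H)=2n-2$. Let $V$ be the relative compactified Jacobian of degree $-1$ over $|H|$, which is of $\Kn$-type. The universal curve $Z\subset S\times|H|$ is a $\bbP^{n-1}$-bundle over $S$. It embeds in $V$ by the Abel map, which sends a point of a curve to its ideal sheaf \cite[Theorem 8.8]{ak}. This subvariety was used in \cite{adm} to construct a $\bbP$-functor.

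The Mukai vector of these ideal sheaves is $v=(1,0,0)-u$, where $u=v(\cO_S(-H))=(1,-H,n)$. Let $\vartheta\colon v^\perp\to\rH^2(V)$ be the Mukai isometry, and let $\zeta$ be the hyperplane class of $|H|$. The family of ideal sheaves has class
\[[\cO]-[\cO(-\zeta)\boxtimes\cO_S(-H)]-[\cO_{\Gamma_p}]\]
on $Z\times S$, where $\Gamma_p$ is the graph of $p$. Hence, for $w=(r,\alpha,s)\in v^\perp$,
\[i^*\vartheta(w)=\pm p^*\alpha\pm(u,w)\zeta\]
with signs independent of $w$. The vector $w_\alpha=(-(\alpha,H)/n,\alpha,0)$ is orthogonal to $u$ and $v$, and has the same square as $\alpha$. So $\mu(\alpha)=\vartheta(w_\alpha)$ satisfies (iii). Since $u$ is not proportional to $v$, the image of $i^*$ also contains $\zeta$. This proves (ii), as both spaces have dimension $23$.
\end{example}

\begin{example}\label{ex:og10}
Let $S$ be a projective K3 surface of Picard number one. Let $M$ be the moduli space of semistable sheaves of rank $2$ with $c_1=0$ and $c_2=4$, and let $V\to M$ be O'Grady's resolution \cite{ogrady}. The sheaves $I\oplus I$, with $I$ an ideal of colength two, form a stratum $S^{[2]}\subset M$. By Lehn--Sorger \cite{ls}, near this stratum $M$ is locally the product of the stratum with $\{A\in\mathfrak{sp}_4:A^2=0\}$. The resolution of the second factor is the cotangent bundle of the Lagrangian Grassmannian of $\bbC^4$, which is a quadric threefold. Thus the reduced preimage of $S^{[2]}$ in $V$ is a smooth fibration in quadric threefolds.

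Let $Z$ be the restriction of this fibration to the Hilbert--Chow divisor of $S^{[2]}$, which is a $\bbP^1$-bundle over $S$. Then $\dim Z=6$ and $b_2(Z)=24$, and (i) holds. The Donaldson map $\mu\colon\rH^2(S)\to\rH^2(V)$ is an isometric embedding by Rapagnetta \cite{rapagnetta}. Its restriction to $S^{[2]}$ is twice the usual map $\rH^2(S)\to\rH^2(S^{[2]})$, up to sign, so $i^*\mu=\pm4p^*$. Finally, an ample class of $V$ and the pullback of an ample class of $M$ span the second cohomology of a fiber of $p$. Hence $i^*$ is surjective, and (ii) follows from $b_2(V)=24$.
\end{example}

\begin{proposition}\label{prop:cores}
Fix two deformation types, each of them $\Kn$-type for some $n$ or $\OG$-type. There are a K3 surface $S$ with $\Pic(S)=0$ and manifolds $V_1,V_2$ of these types with K3 cores $Z_a\to S$. These data extend over the Kuranishi space of $S$, in such a way that $V_a$ has period $\mu_a(\sigma)$ when $S$ has period $\sigma$.
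\end{proposition}
\begin{proof}
Start with one of the two examples. Over the Kuranishi space of its K3 surface, deform $V$ so that its period is $\mu(\sigma)$. By Lemma \ref{lem:invariance}, the class of $Z\subset S\times V$ is annihilated by $\so(\rH^2(S))$, so it remains a Hodge class. By Proposition \ref{prop:semiregular}, $Z$ is semiregular. Hence $Z$ extends over the family, by \cite[Theorem 5.2 and its proof]{bf}; compare Voisin's theorem on the stability of Lagrangian submanifolds \cite{voisinlagrangian}. The conditions of Definition \ref{def:core} persist on nearby fibers.

For each type we have thus obtained a family of cores over a nonempty open subset of the period domain of K3 surfaces. The orthogonal group of the K3 lattice acts ergodically on this domain by Moore's theorem, see \cite{verbitskyergodic}. So the two open subsets meet after a change of marking. Their intersection contains a period with trivial Picard group, and we conclude by the global Torelli theorem.
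\end{proof}

For any member of this family, put
\[L=Z_1\times_SZ_2\subset V_1\times V_2.\]
This is a Lagrangian submanifold, since both symplectic forms restrict to nonzero multiples of the form on $S$. By the Leray spectral sequence, $\rH^2(L)$ is spanned by $\rH^2(Z_1)$ and $\rH^2(Z_2)$. So Proposition \ref{prop:semiregular} applies whenever $V_1$ and $V_2$ are projective. Lemma \ref{lem:invariance} applies with $\nu_1=\lambda_1$ and $\nu_2=-\lambda_2$, and gives orthogonal decompositions of Hodge structures
\begin{equation}\label{eq:decomposition}
\rHt(V_a)=j_a\rHt(S)\oplus C_a.
\end{equation}
Let $\epsilon_a\in\rH^2(V_a)$ be the class restricting to $\frac12c_1(Z_a)$. It remains Hodge when $\Pic(S)=0$, so it lies in $C_a$. Since $c_1(S)=0$, formula \eqref{eq:grr} becomes
\begin{equation}\label{eq:mukaivector}
v(\cO_L)=\bigl(\exp(\epsilon_1)\otimes\exp(\epsilon_2)\bigr)[L].
\end{equation}

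\begin{lemma}\label{lem:rank}
The projection of $[L]$ to $\SH(V_1)\otimes\SH(V_2)$ is a nondegenerate tensor in $E_1\otimes E_2$, where $E_a\subset\SH(V_a)$ is a copy of the standard representation of $\so(\rHt(S))$.
\end{lemma}
\begin{proof}
Let $r_a=p_{a*}i_a^*\colon\SH(V_a)\to\rH^*(S)$. Its image is an ideal, by the projection formula and condition (iii). It contains $1$, as one sees from the $(n_a-1)$-st power of a K\"ahler class. So $r_a$ is surjective. We have
\[\int_Ly_1y_2=\int_Sr_1(y_1)r_2(y_2),\]
so the projection of $[L]$ is a tensor of rank $24$. It is invariant, hence spans a $24$-dimensional subrepresentation $E_a$ in each factor. This representation is nontrivial, because it contains the nonzero projection of $[Z_a]$, which has weight $-2$. The only nontrivial representation of $\so_{24}$ of dimension $24$ is the standard one.
\end{proof}

\begin{lemma}\label{lem:kahler}
Suppose that $\Pic(S)=0$. There is a nonempty open cone $\cK_a\subset C_{a,\R}$ such that every class in the positive cone of $V_a$ whose component in $C_{a,\R}$ belongs to $\cK_a$ is K\"ahler.
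\end{lemma}
\begin{proof}
We have $\NS(V_a)=C_a$. This space is negative definite, so it contains only finitely many primitive MBM classes. The sign of the pairing of a class with any of them depends only on its component in $C_{a,\R}$. Take for $\cK_a$ the chamber containing the component of a K\"ahler class.
\end{proof}

\section{The main construction}\label{sec:construction}

We keep the data of Proposition \ref{prop:cores}, and choose the signs of the $\mu_a$ so that they preserve positive cones. Let $\Pi$ be a positive definite rational quadratic plane such that
\begin{equation}\label{eq:isotropic}
\Pi\oplus C_1\quad\text{and}\quad\Pi\oplus C_2\quad\text{are isotropic.}
\end{equation}
We will embed $\Pi$ in $\rHt(S)$ and move its orthogonal complement into the second cohomology of Fourier--Mukai partners of $V_1$ and $V_2$. An equivalence as in Corollary \ref{cor:kernels} takes the line spanned by $\exp(B)e$ to $\Q f$. So we need isotropic vectors in $\Pi\oplus C_a$ which give rise to admissible slopes.

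\begin{construction}\label{con:lattice}
Choose a prime $\ell>m_0$ such that $\Pi$ is isotropic over $\Q_\ell$. Then $\Pi$ represents a rational number $s>0$ of odd valuation at $\ell$. Let $A=\Pi\oplus\Q z$, with $(z,z)=-s$. This space is isotropic of signature $(2,1)$, so we can write
\[A=\Q e\oplus\Q x\oplus\Q f,\qquad (x,x)=t>0,\]
with $e$ and $f$ spanning a hyperbolic plane orthogonal to $x$, as in a Mukai lattice. Any vector of square $t$ in $\rH^2(S)$, which we again call $x$, determines an embedding $A\subset\rHt(S)$. The choices in the rest of this construction do not depend on that vector.

By \eqref{eq:isotropic}, there are nonzero vectors $w_a\in\Pi$ and $c_a\in C_a$ with $(w_a,w_a)=-(c_a,c_a)$. Let $w_a'$ span the orthogonal complement of $w_a$ in $\Pi$. Since $\Pi$ is positive definite, neither the $e$-coordinate nor the $x$-coordinate vanishes identically on it. After a rational rotation of $w_a$, we may therefore assume that both of these coordinates of $w_a$ are nonzero, and that the $e$-coordinate of $w'_a$ is nonzero.

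The vector $j_a(w_a)+c_a$ is isotropic with nonzero $e$-coordinate $\rho_a$. Hence
\[j_a(w_a)+c_a=\rho_a\exp(b_a)e,\qquad b_a=\xi_a\mu_a(x)+c_a/\rho_a,\qquad\xi_a\in\Q^*.\]
If $y\in\rHt(S)$ is orthogonal to $w_a$, then $\exp(-b_a)j_a(y)$ is orthogonal to $e$. So we can write
\begin{equation}\label{eq:tau}
\exp(-b_a)j_a(y)=\rho(y)\,e+\tau_a(y),\qquad \tau_a(y)\in\rH^2(V_a),
\end{equation}
where $\rho(y)$ is the $e$-coordinate of $j_a(y)$. The map $\tau_a\colon w_a^\perp\to\rH^2(V_a)$ is isometric. Explicitly, if $y_2\in\rH^2(S)$ is the middle component of $y$, then $\tau_a(y)=\mu_a(y_2)-\rho(y)b_a$.

In particular,
\[h_a\coloneqq\tau_a(w'_a)=d_a\mu_a(x)+d'_ac_a\]
for rational numbers $d_a,d'_a$ which depend on neither $x$ nor $c_a$. We have $d'_a\neq0$ by our choice of $w_a$, and $d_a\neq0$ because $h_a$ has positive square. Change the sign of $w'_a$ so that $d_a>0$. The rational vectors with the same square as $c_a$ are dense in the corresponding sphere of $C_{a,\R}$. So we may, and do, choose $c_a$ such that $d'_ac_a\in\cK_a$. Finally, we set
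\[B_a=b_a+\epsilon_a.\]
\end{construction}

\begin{lemma}\label{lem:approximation}
The vectors $x\in\rH^2(S)$ of square $t$ for which both $B_1$ and $B_2$ are admissible are dense among the real vectors of square $t$.
\end{lemma}
\begin{proof}
Let $\Lambda_a=\rH^2(V_a,\Z)$. The vector $B_a$ is the sum of $\xi_a\mu_a(x)$ and a fixed element of $C_a$, so $(B_a,B_a)$ does not depend on $x$. Let $\Sigma$ be the set of primes dividing $k_0$, the discriminants of the $\Lambda_a$, or the denominators of the $(B_a,B_a)$.

Fix $p\in\Sigma$. Call a line in $\Lambda_a\otimes\Q_p$ \emph{good} if its primitive generator has divisibility one in $\Lambda_a\otimes\Z_p$. This is an open condition. Let $I\subset\rH^2(S,\Q_p)$ be a totally isotropic subspace of dimension three. The radical of the bilinear form on $\Lambda_a/p\Lambda_a$ has dimension at most one, since the discriminant group is cyclic. Hence there is a plane $I_a\subset I$ such that all lines in $\mu_a(I_a)$ are good. Choose a nonzero vector $u\in I_1\cap I_2$ and an isotropic vector $u'$ with $(u,u')=1$. The vector
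\[x_p=p^{-m}u+\tfrac12p^mt\,u'\]
has square $t$. If we substitute it for $x$ and let $m$ tend to infinity, then the line spanned by $B_a$ converges to that of $\mu_a(u)$, and the order of $B_a$ modulo $\Lambda_a\otimes\Z_p$ tends to infinity.

The quadric $(x,x)=t$ has a rational point, so it satisfies weak approximation. Take $m$ large, and take a rational point $x$ close to the $x_p$ for $p\in\Sigma$ and to a given real point. Let $k_a$ be the order of $B_a$ modulo $\Lambda_a$. It is divisible by a high power of each $p\in\Sigma$, so $k_0\mid k_a$ and $k_a(B_a,B_a)\in2\Z$. For every prime $p\mid k_a$, the vector $k_aB_a$ is primitive at $p$. It has divisibility one at $p$, by construction if $p\in\Sigma$ and by unimodularity otherwise. Lemma \ref{lem:admissible} now applies to $k_aB_a$.
\end{proof}

\subsection{The transformed complex}
Let $\omega$ be a K\"ahler class of square $t$ on the surface $S$ with $\Pic(S)=0$. By Lemma \ref{lem:kahler}, the class $d_a\mu_a(\omega)+d'_ac_a$ is K\"ahler on $V_a$. Choose $x$ as in Lemma \ref{lem:approximation} and close to $\omega$. Then the Hodge locus of $x$ passes close to the origin of the Kuranishi space.

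We replace $S$, $V_a$ and $L$ by their deformations over a very general nearby point of this locus, and keep the notation. Now $\NS(S)=\Q x$. The classes $h_a$ are ample, by openness of the K\"ahler condition in families. Put
\[T_0=\Pi^\perp=T(S)\oplus\Q z\subset\rHt(S).\]
This is a Hodge structure of signature $(2,20)$.

The class $\tau_a(z)\in\NS(V_a)$ has square $-s$ and is orthogonal to $h_a$. We may therefore apply Corollary \ref{cor:kernels} to $V_a$, $B_a$ and $\tau_a(z)$. This yields equivalences $\Phi_a\colon\Db(V_a)\to\Db(V'_a,\theta_a)$, acting on cohomology by $\Psi_a\exp(-B_a)$. We define
\[K=(\Phi_1\boxtimes\Phi_2)(\cO_L)\in\Db(V'_1\times V'_2,\theta_1\boxtimes\theta_2).\]
It has no negative self-extensions, and it is semiregular by Proposition \ref{prop:semiregular}.

\begin{lemma}\label{lem:transformed}
There exist isometric embeddings of Hodge structures $\iota_a\colon T_0\to\rH^2(V'_a)$ and a class $D\in\NS(V'_1\times V'_2)$ with the following properties.
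\begin{enumerate}
\item The orthogonal complement $P_a$ of $\iota_a(T_0)$ contains an ample class.
\item The class $\upsilon=\exp(D)v(K)$ is annihilated by $\so(T_0)$, acting through $\iota_1$ and $\iota_2$.
\item The projection of $\upsilon$ to $\SH(V_1')\otimes\SH(V_2')$ has a nonzero component in the tensor product of the isotypic components of the standard representation of $\so(T_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:mukaivector},
\[v(K)=\bigl(\Psi_1\exp(-b_1)\otimes\Psi_2\exp(-b_2)\bigr)[L].\]
So $v(K)$ is annihilated by $\so(\rHt(S))$, acting through the embeddings $g_a=\widetilde\Psi_a\exp(-b_a)j_a$. Define $\iota_a=\widetilde\Psi_a\tau_a|_{T_0}$. Since $\widetilde\Psi_a$ sends $e$ to a multiple of $f$, formula \eqref{eq:tau} shows that $g_a=\iota_a$ on $T(S)$, and that $g_a(z)-\iota_a(z)\in\Q f$.

As $(z,z)\neq0$, there is a rational multiple $D_a$ of the Hodge class $\iota_a(z)$ such that $\exp(D_a)g_a=\iota_a$ on all of $T_0$. With $D=D_1+D_2$, this proves (ii). The space $P_a$ is the orthogonal complement of $\iota_a(z)$ in $\NS(V'_a)$, so (i) is the last assertion of Corollary \ref{cor:kernels}.

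As a representation of $\so(T_0)$, the space $\rHt(S)$ is the sum of the standard representation and a trivial one. So (iii) holds for $[L]$ by Lemma \ref{lem:rank}. The maps $\exp(D_a)\Psi_a\exp(-b_a)$ intertwine the actions of $\so(T_0)$ and commute with the projections to $\SH$. Hence (iii) holds for $\upsilon$.
\end{proof}

\begin{theorem}\label{thm:family}
There is a nonempty open subset $\fD$ of the period domain of $T_0$ with the following property. For each $\sigma\in\fD$, there are projective deformations $X_{1,\sigma}$ of $V_1'$ and $X_{2,\sigma}$ of $V_2'$, with periods $\iota_1(\sigma)$ and $\iota_2(\sigma)$, such that
\[\iota_2\iota_1^{-1}\colon T(X_{1,\sigma})\to T(X_{2,\sigma})\]
is algebraic.
\end{theorem}
\begin{proof}
Let $\fD$ be a small ball around the period of $S$, and define $X_{a,\sigma}$ by the local Torelli theorem. The classes in $P_a$ remain Hodge, so this is a polarized deformation by Lemma \ref{lem:transformed}(i). The operator which acts by $p-q$ on $\rH^{p,q}(X_{1,\sigma}\times X_{2,\sigma})$ belongs to $\so(T_0)_\bbC$. This Lie algebra annihilates $\upsilon$ and the Todd class. Hence $\exp(D)\ch(K)$ remains Hodge over $\fD$.

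Embed $V'_a$ in projective space by a high multiple of an ample class in $P_a$. After shrinking $\fD$, our family is pulled back from the product of the open subsets of the two Hilbert schemes which parametrize smooth varieties. By Cattani--Deligne--Kaplan \cite{cdk}, the component of the locus of Hodge classes which contains $\exp(D)\ch(K)$ is algebraic. Let $\mathcal B$ be an irreducible component of it containing the image of $\fD$. Over $\mathcal B$ the class extends tautologically to a flat section, so Theorem \ref{thm:perry} applies to $K$. Shrinking $\fD$ again, we conclude that $\upsilon$ is algebraic on $X_{1,\sigma}\times X_{2,\sigma}$ for all $\sigma\in\fD$.

It remains to extract the isometry from $\upsilon$. Write $X_a=X_{a,\sigma}$. The ring $\SH(X_a)$ is a quotient of $\operatorname{Sym}(P_a)\otimes\operatorname{Sym}(T_0)$. In $\operatorname{Sym}(T_0)$, the copies of the standard representation are spanned by the products of $T_0$ with powers of the dual quadratic form. So the standard isotypic component of $\SH(X_a)$ is spanned by classes $m\cdot\iota_a(\alpha)$, where $\alpha\in T_0$ and $m$ is a monomial in $q^\vee$ and elements of $P_a$. Such monomials are algebraic by Lemma \ref{lem:lsc}.

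The Poincar\'e pairing is $\so(T_0)$-invariant, so it is nondegenerate on this isotypic component. By Lemma \ref{lem:transformed}(iii), there are thus monomials $m_1,m_2$ such that the bilinear form
\[\beta(\alpha_1,\alpha_2)=\int_{X_1\times X_2}\upsilon\cdot(m_1\alpha_1\otimes m_2\alpha_2)\]
on $\rH^2(X_1)\times\rH^2(X_2)$ is nonzero on $\iota_1(T_0)\times\iota_2(T_0)$. Since $\beta$ is $\so(T_0)$-invariant, Schur's lemma gives $c\in\Q^*$ with
\[\beta(\iota_1\alpha,\alpha_2)=c\,(\iota_2\alpha,\alpha_2)\qquad\text{for all }\alpha\in T_0,\ \alpha_2\in\rH^2(X_2).\]
The form $\beta$ corresponds to an algebraic map $\rH^2(X_1)\to\rH^{4n_2-2}(X_2)$. By \eqref{eq:fujiki}, this map sends $\iota_1\alpha$ to a fixed nonzero multiple of $h^{2n_2-2}\iota_2\alpha$, where $h\in P_2$ is ample. We finish by composing with the inverse Lefschetz map of Lemma \ref{lem:lsc}.
\end{proof}

\section{Applications to Hodge isometries}\label{sec:applications}

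\subsection{Isometries within one deformation type}
To pass from the family of Theorem \ref{thm:family} to arbitrary varieties, we need the case of Conjecture \ref{conj:main} in which the two types agree. For $\OG$-type we follow the method of Buskin and Markman, using the bundles of Hartlieb--Shah.

\begin{proposition}\label{prop:sametype}
Let $X$ and $X'$ be deformation equivalent projective manifolds of $\Kn$- or $\OG$-type. Then every Hodge isometry $T(X)\to T(X')$ is algebraic.
\end{proposition}
\begin{proof}
By Witt's theorem, the isometry extends to a Hodge isometry $\rH^2(X)\to\rH^2(X')$. For $\Kn$-type the result is then \cite[Theorem 1.1]{markmanalgebraic}.

For $\OG$-type, let $G$ be the set of $g\in\Orth(\Lambda_\Q)$ with the following property: whenever $(X,\eta)$ and $(X',\eta')$ are marked projective manifolds and $\eta'^{-1}g\eta$ is a Hodge isometry, its restriction to $T(X)$ is algebraic. By surjectivity of the period map and Huybrechts' projectivity criterion, $G$ is closed under composition.

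An integral Hodge isometry is a parallel transport operator up to sign \cite{onorati}. By \cite[Theorem 1.6]{markmansurvey}, it then agrees up to sign on $T(X)$ with the map induced by a birational map. Hence $\Orth(\Lambda)\subset G$.

Next we show that $\phi_k\in G$. The two components of the marked moduli space are exchanged by $-1$, so by the previous paragraph it suffices to consider points of $\fM^0_{\phi_k}$. Recall from \cite{taelman} that $\SH(X)$ is identified with a subrepresentation of $\operatorname{Sym}^5\rHt(X)$, on which $\Psi$ is induced by $\pm\widetilde\Psi$. For $h$ ample and $\alpha\in T(X)$, the classes $h^8\alpha$ and $\alpha$ correspond to $\alpha f^4$ and $\alpha e^4$, up to fixed nonzero factors. So the algebraic map $\alpha\mapsto\Psi(h^8\alpha)$ is a nonzero multiple of $\widetilde\Psi|_{T(X)}$, as required. It follows that $G$ contains the reflection $s_u$ in every vector $u$ of divisibility one and square $2k$, for every positive multiple $k$ of $k_0$.

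We claim that these reflections and $\Orth(\Lambda)$ generate $\Orth(\Lambda_\Q)$. Write $\Lambda=U\oplus\Lambda'$, and let $\gamma$ be one of the two standard basis vectors of $U$. For $y\in\Lambda'_\Q$, the Eichler transvection $E(\gamma,y)$ is the isometry which fixes $\gamma$ and sends $v\in\Lambda'_\Q$ to $v-(v,y)\gamma$. It depends additively on $y$. If $u\in\Lambda'$ has divisibility one and square $2k$, then so does $u+\gamma$, and
\[s_us_{u+\gamma}=E(\gamma,u/k).\]
Such vectors $u$ span $\Lambda'$. To see this, write $\Lambda'=\langle u_1,u_2\rangle\oplus\Lambda''$ with the first summand a hyperbolic plane. Their span contains $u_1+y+(k-\frac12(y,y))u_2$, and hence $y-\frac12(y,y)u_2$, for all $y\in\Lambda''$. Comparing $y$, $y'$ and $y+y'$ with $(y,y')=1$, we obtain $u_2$, and then all of $\Lambda'$.

Letting $k$ vary, we obtain $E(\gamma,y)$ for all $y\in\Lambda'_\Q$ and both choices of $\gamma$. These transvections generate the kernel of the spinor norm on $\SO(\Lambda_\Q)$ \cite{eichler}. Finally, the reflections in vectors of square $2k$, together with the integral reflections in vectors of square $\pm2$, generate the image $\{\pm1\}\times\Q^*/\Q^{*2}$ of the determinant and the spinor norm. This proves the claim.
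\end{proof}

\subsection{Isometries between different deformation types}

\begin{theorem}\label{thm:main}
Let $X_1$ and $X_2$ be projective, each of them a K3 surface or a manifold of $\Kn$-, generalized Kummer or $\OG$-type. Then every Hodge isometry $\varphi\colon T(X_1)\to T(X_2)$ is algebraic.
\end{theorem}
\begin{proof}
Suppose first that $X_a$ is of generalized Kummer type. Then $T(X_a)$ has rank at most $6$, so it is Hodge isometric to the transcendental lattice of a projective K3 surface. It also embeds in $(U^{\oplus3}\oplus\langle-m\rangle)_\Q$ for some $m>0$. The Kuga--Satake correspondence is algebraic for $X_a$ by Voisin \cite{voisinkummer}, and for K3 surfaces whose transcendental lattice has such an embedding by Floccari \cite[Theorem 5.11]{floccari}. By Varesco \cite[Theorem 4.5]{varesco} and the Lefschetz standard conjecture in degree two for $X_a$ \cite{foster}, the isometry and its inverse are algebraic. So we may replace $X_a$ by a K3 surface.

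A K3 surface may in turn be replaced by its Hilbert square. In view of Proposition \ref{prop:sametype}, we may thus assume that both varieties are of $\Kn$-type with $n\geq2$ or of $\OG$-type, and that at least one is of $\Kn$-type.

Take cores for the two types as in Proposition \ref{prop:cores}. The rational BBF lattice of a manifold of $\Kn$-type embeds in the rational Mukai lattice. So $T=T(X_1)\simeq T(X_2)$ embeds isometrically in $\rHt(S)$. Let $R$ be its orthogonal complement, which has positive index two. By \eqref{eq:decomposition} and Witt cancellation,
\[R\oplus C_a\simeq\NS(X_a)\oplus U_\Q.\]
This space is isotropic, so its rational isotropic vectors are dense in its real isotropic cone.

Choose an orthogonal basis of a positive plane in $R_\R$. Since $C_a$ is nonzero and negative definite, we can find rational isotropic vectors $(w_a,c_a)\in R\oplus C_a$ such that $w_1,w_2$ are close to this basis. Then $\Pi=\langle w_1,w_2\rangle$ is positive definite and satisfies \eqref{eq:isotropic}. Apply Section \ref{sec:construction} to $\Pi$. By Witt's theorem, the resulting space $T_0$ is isometric to the orthogonal complement of $\Pi\subset R\subset\rHt(S)$. In particular, we obtain an isometric embedding $T\subset T_0$.

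Let $\sigma\in T_\bbC$ be the period. The group $\SO(T_{0,\R})$ acts transitively on the period domain of $T_0$, and its rational points are dense. So there is $g\in\SO(T_0)$ with $g\sigma\in\fD$. The maps $\iota_ag\colon T\to T(X_{a,g\sigma})$ are Hodge isometries, and $\varphi$ factors as
\[T(X_1)\xrightarrow{\ \iota_1g\ }T(X_{1,g\sigma})\xrightarrow{\ \iota_2\iota_1^{-1}\ }T(X_{2,g\sigma})\xrightarrow{\ \varphi\circ(\iota_2g)^{-1}\ }T(X_2).\]
The outer maps are algebraic by Proposition \ref{prop:sametype}, and the middle one by Theorem \ref{thm:family}.
\end{proof}

\begin{example}\label{ex:new}
Let $Y$ be of $\mathrm{K}3^{[8]}$-type, with Picard group generated by a class of square $26$. The orthogonal complement of $T(Y)$ in the rational Mukai lattice is $\Pi=\langle14\rangle\oplus\langle26\rangle$. For $\OG$-type we have $C\simeq A_2(-1)_\Q$, which represents $-14$. So $\Pi\oplus C$ is isotropic, and there is a projective manifold $X$ of $\OG$-type, of Picard number two, with $T(X)\simeq T(Y)$.

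On the other hand, $\Pi$ does not represent $2$, because $7$ is not a square modulo $13$. Hence $T(X)$ does not embed in the rational BBF lattice of $\mathrm{K}3^{[2]}$-type. It is therefore not isometric to the transcendental lattice of a K3 surface, of the Fano variety of lines of a cubic fourfold, or of a locally trivial deformation of O'Grady's singular moduli space. Theorem \ref{thm:main} nevertheless relates $X$ and $Y$ by an algebraic cycle.
\end{example}

\subsection{Hodge classes and transcendental motives}

\begin{corollary}\label{cor:cm}
Let $X_1$ and $X_2$ be as in Theorem \ref{thm:main}, with Hodge isometric transcendental lattices. If $F=\operatorname{End}_{\mathrm{Hdg}}T(X_1)$ is $\Q$ or a CM field, then every Hodge class in $\rH^2(X_1)\otimes\rH^2(X_2)$ is algebraic.
\end{corollary}
\begin{proof}
In both cases $F$ is spanned over $\Q$ by isometries, see \cite{huybrechts}. So all Hodge morphisms $T(X_1)\to T(X_2)$ are algebraic. As in Lemma \ref{lem:lsc}, the Lefschetz standard conjecture in degree two shows that the dual BBF tensor in $T(X_1)\otimes T(X_1)$ is algebraic. Applying the Hodge morphisms to its second factor gives all Hodge classes in $T(X_1)\otimes T(X_2)$. The remaining Hodge classes are combinations of products of divisors.
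\end{proof}

\begin{corollary}\label{cor:partners}
Let $X$ be projective of $\OG$-type, with Picard number $\rho\geq3$. There are a projective manifold $Y$ of $\Kn$-type, for some $n$, and a Hodge isometry $T(X)\to T(Y)$ which is algebraic together with its inverse. If $\rho\geq5$, one can take $Y$ to be a K3 surface.
\end{corollary}
\begin{proof}
By the Hasse--Minkowski theorem, a rational quadratic space embeds in another one as soon as it does so over $\R$ and the codimension is at least three. The space $T(X)$ has signature $(2,22-\rho)$. So it embeds in the rational K3 lattice if $\rho\geq5$, and in the rational Mukai lattice if $\rho\geq3$. In the second case it is orthogonal to a positive vector, which we can scale to have square $2n-2$. It then embeds in the rational BBF lattice of $\Kn$-type. Surjectivity of the period map and the projectivity criterion provide $Y$, and Theorem \ref{thm:main} applies.
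\end{proof}

\end{document}
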